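\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\opt{\mathrm{OPT}}
\def\val{\mathrm{VAL}}
\def\loss{\mathrm{loss}}
\def\sub{\mathrm{sub}}
\def\est{\mathrm{est}}
\def\dev{\mathrm{dev}}
\def\cost{\mathrm{cost}}
\def\TV{\mathrm{TV}}

\title{A polylogarithmic space \(\tilde O(\sqrt{\log \Delta})\)-approximation for\\ transshipment on grids and planar earth mover's distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a linear sketch of polylogarithmic size for the cost of transshipment on the grid \([\Delta]^d\), also known as earth mover's distance, in any fixed dimension \(d\).
Its approximation ratio is \(O(\sqrt{\log \Delta}\,(\log\log \Delta)^2)\).
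It yields a one-pass algorithm for streams of insertions and deletions whose space, update time, and query time are all polylogarithmic.
Even in the plane, the best ratio in polylogarithmic space had remained within a \(\log\log\Delta\) factor of the \(O(\log \Delta)\) bound that Indyk proved in 2004.

That bound comes from a \emph{linear cost approximator}, a matrix \(P\) for which \(\|Pb\|_1\) estimates the cost of routing the demands \(b\).
No such matrix has ratio \(o(\log\Delta)\) on the grid.
We keep a standard \(P\) but decode \(Pb\) nonlinearly: we use the magnitudes of its fine-scale entries to guess where short flow paths lie, and we fit directions to those guesses so as to explain its coarse-scale entries.
A martingale argument shows that a good fit exists.
The fit can be organized as a dynamic program of depth \(O(\log\log\log\Delta)\), which is shallow enough to evaluate from a sketch.
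\end{abstract}

\section{Introduction}

Fix a dimension \(d \geq 2\), let \([\Delta] = \{0, \dots, \Delta - 1\}\), and consider the grid graph on \([\Delta]^d\) with unit edge costs.
A vector of \emph{demands} \(b \in \Z^{[\Delta]^d}\) is \emph{proper} if its entries sum to zero.
We write a \emph{flow} as a finitely supported function \(f : \Z^d \to \R^d\), where \(f_i(y)\) is the amount sent from \(y\) to \(y + e_i\).
Its net outflow at \(y\) is \((If)(y) = \sum_i (f_i(y) - f_i(y - e_i))\), and its cost is \(\|f\| = \sum_{y,i} |f_i(y)|\).
The \emph{transshipment} cost \(\opt(b)\) is the least cost of a flow with \(If = b\).
Some optimal flow stays inside \([\Delta]^d\).

If \(b\) is the difference of two multisets of points, then \(\opt(b)\) is the cost of a cheapest perfect matching between them in the \(\ell_1\) metric, that is, their \emph{earth mover's distance}.
Using another norm on \(\R^d\) changes it by only a constant factor.

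We study how well \(\opt(b)\) can be estimated from a short \emph{linear sketch}, meaning the image of \(b\) under a random matrix with few rows.
Such a sketch can be maintained in one pass over a \emph{turnstile stream} of additive updates to \(b\), and sketches held by different parties can be subtracted.
The streaming and sketching complexity of planar earth mover's distance are Problems 7 and 49 in the list of open problems in sublinear algorithms~\cite{sublinear}.

\subsection{Recent results}

A \emph{linear cost approximator} with ratio \(\alpha\) is a matrix \(P\) satisfying \(\opt(b) \leq \|Pb\|_1 \leq \alpha\, \opt(b)\) for all proper \(b\).
These matrices drive the fast approximation schemes for transshipment, through the methods of Sherman~\cite{She17} and Zuzic~\cite{Zuz23}.
They have been built for point sets~\cite{KNP21,FL23}, and Fox~\cite{Fox23} gave a simple deterministic construction for arbitrary graphs with positive edge costs.
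In those algorithms \(\alpha\) affects only the running time, because repeated applications of \(P\) to residual demands remove the error.

A one-pass algorithm cannot return to its input in this way.
Indyk~\cite{Ind04}, building on the quadtree embeddings of~\cite{Cha02,IT03}, applied an \(\ell_1\) sketch to \(Pb\) and obtained ratio \(O(\log\Delta)\) in polylogarithmic space.
A better \(P\) is not available.
Naor and Schechtman~\cite{NS07} showed that embedding planar earth mover's distance in \(L_1\) requires distortion \(\Omega(\sqrt{\log\Delta})\), and Gartland and Ostrovskii~\cite{GO26} recently raised this to the tight bound \(\Omega(\log\Delta)\).

Andoni, Do Ba, Indyk, and Woodruff~\cite{ADIW09} obtained ratio \(O(1/\delta)\) in space roughly \(\Delta^{\delta}\) by using a quadtree of large degree.
In polylogarithmic space their tradeoff gives at best \(O(\log\Delta / \log\log\Delta)\).
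It is still the bound quoted in recent work on geometric streams~\cite{PSW26}.
Other results give ratio \(O(\log n)\) for sets of \(n\) points in the plane~\cite{BI14}, handle inputs in which one side has few distinct points~\cite{YO14}, or address high dimensions~\cite{CJLW22}.
On the negative side, Andoni, Krauthgamer, and Razenshteyn~\cite{AKR15} ruled out sketches with both constant size and constant ratio.

\subsection{Our results}

We give a linear sketch of polylogarithmic size with approximation ratio
\[O\big(\sqrt{\log\Delta}\,(\log\log\Delta)^2\big).\]
Updates and queries take polylogarithmic time (Theorem~\ref{thm:main}).
To our knowledge, this is the first ratio of the form \(\log^{1 - \Omega(1)} \Delta\) in polylogarithmic space, and it is nearly quadratically better than any linear cost approximator can achieve.
For sets of \(n\) points, \(\Delta\) can be replaced in the ratio by \(n \log\Delta\) (Corollary~\ref{cor:points}).
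We do not obtain a constant ratio, and we do not claim that the square root is optimal.
The only results we use as black boxes are two standard \(\ell_1\) sketches.

\subsubsection*{A nonlinear cost approximator}

Let \(L \approx \lg \Delta\) be the number of scales.
We start from a linear cost approximator that records the demand near each grid point at each scale, using smooth weights as in~\cite{KNP21,FL23}.
It loses a factor of \(L\) for a simple reason.
One unit of flow on a single edge is visible at every coarser scale, so it is paid for \(L\) times.
To avoid this we must recognize when a coarse coefficient is already explained by short flow paths, without knowing those paths.

The coefficients themselves tell us roughly where to look.
Let \(\tau_v\) be the total magnitude of the coefficients stored inside a quadtree cell \(v\).
We guess that the flow in \(v\) has a single direction and is distributed among the subcells \(u\) in proportion to \(\tau_u\).
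The guess has just \(d\) free parameters, which form the \emph{label} of \(v\).
We pay for the coefficients that the guess fails to predict, and for changes of label as we descend the tree.
Every labeling yields an upper bound on \(\opt(b)\), up to a constant factor.

The guess can be wrong at any one scale, but it cannot be very wrong at many scales.
The density of an optimal flow with respect to \(\tau\) behaves as a martingale down the quadtree, with an entropy budget of \(O(\log L)\).
Its \(L\) increments therefore sum to \(O(\sqrt{L \log L})\) in absolute value.
This step uses a familiar argument, in the spirit of Pinsker's inequality and of square function estimates for martingales~\cite{Dav70}.
Data-dependent weights on a quadtree also appear in~\cite{CJLW22}, where they estimate the cost of a greedy matching.

\subsubsection*{A shallow dynamic program}

The best labeling is given by a dynamic program with \(L\) alternations of sums and minima.
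Precision sampling, which Andoni, Krauthgamer, and Onak introduced to evaluate a similar recursion for edit distance~\cite{AKO10,AKO11}, can estimate such a program.
Related nested sampling appears in~\cite{ADIW09,CCJLW23}.
However, each alternation multiplies the size of the sketch, so \(L\) of them are far too many.

We instead group the scales into nested windows of lengths about \(L, L^{1/2}, L^{1/4}, \dots, 1\), and we compare the label of each window with that of the enclosing window.
This sequence has two useful properties.
First, each of its \(O(\log\log L)\) stages costs no more in the martingale bound than the original \(L\) steps did.
Second, the sampling overhead of a stage is essentially its window length, and the product of the window lengths is only \(O(L^2)\).

\subsection{Organization}

Section~\ref{sec:norms} records the sketches we use.
Section~\ref{sec:quadtree} sets up the quadtree and its linear cost approximator.
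Section~\ref{sec:approximator} defines the nonlinear approximator, and Section~\ref{sec:analysis} bounds its ratio.
Section~\ref{sec:sketch} shows how to evaluate it from a sketch.
The main theorem is in Section~\ref{sec:main}.

Throughout, \(|\cdot|\) is the \(\ell_1\) norm on \(\R^d\) or \(\R^{d+1}\), and \(\|\cdot\|\) is the \(\ell_1\) norm of any longer vector.
Hidden constants, including those in exponents, may depend on \(d\).
We assume that \(b \neq 0\) and that \(\Delta\) exceeds a suitable constant, and we abbreviate \(\opt(b)\) to \(\opt\).

\section{Norm sketches}
\label{sec:norms}

Let \(z\) be an integer vector whose dimension and entries are bounded by \(N\).
We use the following two linear sketches.
The stated bounds cover space in bits (including random bits), update time, and query time, and each sketch fails with probability at most \(\delta\).
\begin{itemize}
\item The norm \(\|z\|\) can be estimated within a factor \(1 \pm \gamma\) with bounds \((\gamma^{-1} \log (N/\delta))^{O(1)}\)~\cite{Ind06,KNW10}.
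\item Every coordinate of \(z\) can be estimated, on request, within \(\pm\|z\|/B\) with bounds \((B \log (N/\delta))^{O(1)}\)~\cite{CM05}.
\end{itemize}
A routine hashing argument extends the first sketch to many vectors at once.

\begin{lemma}
\label{lem:family}
Let \((z_\iota)\) be a family of integer vectors with \(O(\log N)\)-bit names, whose total dimension and entries are bounded by \(N\).
Let \(S = \sum_\iota \|z_\iota\|\), let \(B \geq 1\), and let \(0 < \gamma \leq 1/4\).
There is a linear sketch with bounds \((B \gamma^{-1} \log N)^{O(1)}\) that, with probability at least \(0.99\), provides both of the following:
\begin{enumerate}
\item[(a)] an estimate of any requested coordinate of any \(z_\iota\), with error at most \(S/B\);
\item[(b)] nonnegative estimates of all the norms \(\|z_\iota\|\), with errors at most \(\gamma\|z_\iota\| + S/B\), given as a list of the nonzero estimates.
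\end{enumerate}
\end{lemma}
\begin{proof}
For (a), apply the second sketch to the concatenation of the family.

For (b), hash the names pairwise independently into \(\lceil 16B \rceil\) buckets, and repeat this \(O(\log N)\) times independently.
Each bucket keeps a norm sketch of the concatenation of its vectors.
For each bit position and each bit value, it also keeps a norm sketch of those of its vectors whose names have that value in that position.
Choose \(\delta\) so that all these sketches succeed with probability \(0.999\).

Call a repetition \emph{good} for \(\iota\) if the other vectors in the bucket of \(\iota\) have total norm at most \(S/(4B)\).
By Markov's inequality this has probability at least \(3/4\).
So with probability \(0.999\), most repetitions are good for every \(\iota\).
The median of the bucket estimates for \(\iota\) then has the required accuracy.
If \(\|z_\iota\| > S/B\), then in a good repetition we recover the name \(\iota\) by comparing the two sketches for each bit position.
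We decode one name from every bucket in this way and report the median estimate for each valid name.
All other vectors receive the estimate \(0\).
\end{proof}

\section{Quadtree coefficients}
\label{sec:quadtree}

Let \(J := \lceil \lg \Delta \rceil\), \(r := \lceil \lg J \rceil + 2\), and \(L := J + r\).
Then \(L \leq 2^r = O(L)\).
We translate \(b\), together with a fixed optimal flow \(f^*\) inside \([\Delta]^d\), by a uniformly random \emph{shift} in \([2^{L-1}]^d\).

The \emph{root} is the cube \([2^L]^d\).
Its dyadic subcubes of side \(2^\ell\) are the \emph{cells} of \emph{level} \(\ell\) and \emph{depth} \(L - \ell\).
We write \(p(v)\) for the parent of a cell \(v\).
For \(z \in \R^d\), let \(z \mathbf{u}_v\) be the flow that equals \(z / 2^{d\ell}\) at each point of the level \(\ell\) cell \(v\) and is zero elsewhere.
For a flow \(g\), let \(g|_v\) be its restriction to \(v\).

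For \(0 \leq j \leq J\) and \(x \in 2^j \Z^d\), define the hat function
\[\psi_{j,x}(y) := 2^j \prod_{i=1}^d \max\{0,\ 1 - |y_i - x_i| / 2^j\}.\]
Let \(P_j b\) be the vector with entries \(\langle b, \psi_{j,x} \rangle\), indexed by \(x \in 2^j\Z^d\), and let \(T_j := P_j I\).
Summation by parts gives
\begin{equation}
\label{eq:parts}
(T_j g)(x) = \sum_y \langle g(y), D\psi_{j,x}(y) \rangle, \qquad \text{where } D\psi(y)_i := \psi(y) - \psi(y + e_i).
\end{equation}
The vector \(D\psi_{j,x}(y)\) vanishes unless \(y\) lies in the \emph{box} \(x + [-2^j, 2^j)^d\), and each \(y\) lies in \(2^d\) such boxes.

\begin{lemma}
\label{lem:hats}
Let \(g\) be a flow, let \(u\) be a cell of level \(\ell\), and let \(z \in \R^d\).
\begin{enumerate}
\item[(a)] \(\|T_j g\| \leq 2^d \|g\|\).
\item[(b)] If \(\ell \leq j\), \(g\) is supported in \(u\), and \(\sum_y g(y) = 0\), then \(\|T_j g\| = O((2^\ell - 1) 2^{-j} \|g\|)\).
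\item[(c)] \(\|T_j (z \mathbf{u}_u)\| \leq 2^{j + 1 - \ell} |z|\).
\end{enumerate}
\end{lemma}
\begin{proof}
Within a level \(j\) cell, each entry of \(D\psi_{j,x}(y)\) is, up to sign, either zero or a product of \(d - 1\) affine functions with values in \([0,1]\) and slopes \(\pm 2^{-j}\).
The entries are thus bounded by \(1\), which gives (a).
They vary by at most \(d (2^\ell - 1) 2^{-j}\) over \(u\), which gives (b) after subtracting their values at one point of \(u\) in~\eqref{eq:parts}.
For (c), the functions \(\psi_{j,x}\) are nonnegative and sum to \(2^j\), so \(\|T_j g\| \leq 2^j \|Ig\|\).
Also \(\|I(z\mathbf{u}_u)\| \leq 2^{1 - \ell}|z|\), because each coordinate of this flow has nonzero net outflow only along two faces of \(u\).
\end{proof}

\begin{lemma}
\label{lem:residual}
For every flow \(g\), we have \(\opt \leq \|g\| + d \sum_{j=0}^{J} \|P_j b - T_j g\|\).
\end{lemma}
\begin{proof}
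By duality, \(\opt = \langle b, \phi \rangle\) for some \(\phi : \Z^d \to \R\) that is \(1\)-Lipschitz in the \(\ell_1\) metric.
The support of \(b\) has diameter less than \(d2^J\), so after adding a constant and truncating we may assume \(|\phi| \leq d 2^J\).

Let \(\phi_j := 2^{-j} \sum_x \phi(x) \psi_{j,x}\) be the multilinear interpolant of \(\phi\) on \(2^j \Z^d\), so that \(\phi_0 = \phi\).
The function \(\phi_{j+1}\) is multilinear on the cubes of the finer grid as well.
Hence \(\phi_j - \phi_{j+1} = 2^{-j} \sum_x (\phi(x) - \phi_{j+1}(x)) \psi_{j,x}\), and here \(|\phi(x) - \phi_{j+1}(x)| \leq d 2^j\).
Telescoping, \(\phi = \sum_{j \leq J} \sum_x c_{j,x} \psi_{j,x}\) with every \(|c_{j,x}| \leq d\).
Finally, \(\langle b, \phi \rangle = \langle Ig, \phi \rangle + \langle b - Ig, \phi \rangle\).
The first term is at most \(\|g\|\), and the expansion of \(\phi\) bounds the second.
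\end{proof}

We store each coefficient in a cell that is \(r\) levels larger than its hat function.
For a cell \(v\) of level \(j + r\) with \(j \geq 0\), let \(\beta_v\) be \(P_j b\) with all entries \(x \notin v\) set to zero.
Every nonzero entry of \(P_j b\) is indexed by a point of the root, so the vectors \(\beta_v\) of that level sum to \(P_j b\).
For cells of level less than \(r\), let \(\beta_v := 0\).
The \emph{weight} of a cell is
\[\tau_v := \sum_{w \subseteq v} \|\beta_w\|.\]
Lemma~\ref{lem:residual} with \(g = 0\), and Lemma~\ref{lem:hats}(a) with \(g = f^*\), give the usual logarithmic approximation:
\begin{equation}
\label{eq:log}
\opt / d \leq \tau_{\mathrm{root}} \leq 2^d L \cdot \opt.
\end{equation}

\section{A nonlinear cost approximator}
\label{sec:approximator}

\subsection{Losses: Predicting the coefficients}

Let \(v\) be a cell of level \(\ell = j + r\) with \(j \geq 0\).
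Let \(\sub(v)\) be the set of cells of level \(\max\{\ell - 2r, 0\}\) inside \(v\).
A vector \(h \in \R^d\) stands for the guess that the flow in each \(u \in \sub(v)\) sums to \(\tau_u h\).
The \emph{loss} of this guess is
\[\loss_v(h) := \Big\| \beta_v - T_j \sum_{u \in \sub(v)} \tau_u h\, \mathbf{u}_u \Big\|.\]
Cells of level less than \(r\) have loss zero.
In all cases \(\loss_v(0) = \|\beta_v\|\).
By Lemma~\ref{lem:hats}(a), \(\loss_v\) is \(2^d \tau_v\)-Lipschitz.

\subsection{Anchors: Grouping the scales}

Let \(\lambda_0\) be the smallest power of two greater than \(L\).
Let \(\lambda_i := 2^{\lfloor (\lg \lambda_{i-1}) / 2 \rfloor}\), stopping at the first index \(k\) with \(\lambda_k = 1\).
Each \(\lambda_i\) divides \(\lambda_{i-1}\), and
\begin{equation}
\label{eq:windows}
\sqrt{\lambda_{i-1} / 2} \leq \lambda_i \leq \sqrt{\lambda_{i-1}}, \qquad k = O(\log\log L), \qquad \prod_{i=0}^{k} \lambda_i \leq \lambda_0^2 \leq 4L^2.
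\end{equation}

An \emph{anchor} of \emph{stage} \(i\) is a pair \(a = (i, v)\), where \(v\) is a cell whose depth is a multiple of \(\lambda_i\).
Its weight is \(\tau_a := \tau_v\).
For a cell \(v\) of depth \(t\), let \(A_i(v)\) be the stage \(i\) anchor whose cell is the ancestor of \(v\) at depth \(\lambda_i \lfloor t / \lambda_i \rfloor\).
The \emph{parent} of \(a = (i, v)\) is \(p(a) := A_{i-1}(v)\).

The anchors form a tree of height \(k\).
Its root is \((0, \mathrm{root})\), its leaves are the pairs \((k, v)\) for all cells \(v\), and the path to \((k,v)\) is \(A_0(v), \dots, A_k(v)\).
A stage \(i - 1\) anchor has at least one and at most \(\lambda_{i-1} 2^{d \lambda_{i-1}}\) children.
Stage \(i\) uses at most \(\lambda_0 / \lambda_i\) depths, and these numbers sum to at most \(4L\).
Writing \(c \preceq a\) when \(c\) is in the subtree of \(a\), we therefore have
\begin{equation}
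\label{eq:total}
\sum_{c \preceq a} \tau_c \leq 4L \tau_a.
\end{equation}

\subsection{Labelings: Estimating the cost}

Let \(H\) be the set of \(h \in (L^{-3}\Z)^d\) with \(|h| \leq 1\).
It has \(L^{O(1)}\) elements.
A \emph{labeling} assigns a vector \(h_a \in H\) to every anchor.
With the convention that the parent of the root has label \(0\), its cost is
\[\cost(h) := \sum_{a} \Big( r \tau_a |h_a - h_{p(a)}| + \frac{\tau_a}{L^2} \Big) + \sum_v \loss_v(h_{(k,v)}).\]
Our estimate of \(\opt\) is \(\val := \min_h \cost(h)\).
The terms \(\tau_a / L^2\) sum to \(O(\opt)\) by~\eqref{eq:log} and~\eqref{eq:total}.
Their only purpose is to absorb errors in Section~\ref{sec:sketch}.

\section{Cost approximation analysis}
\label{sec:analysis}

We first turn any labeling into a flow, and then turn the optimal flow into a labeling.

\subsection{A flow based on a labeling}

\begin{lemma}
\label{lem:lower}
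For every shift, \(\opt = O(\val)\).
\end{lemma}
\begin{proof}
Fix a labeling.
For each cell let \(h_v := h_{(k,v)}\), let \(h_{p(\mathrm{root})} := 0\), and let
\[\TV := \sum_v \tau_v |h_v - h_{p(v)}|.\]
We claim that \(\TV \leq 2 \sum_a \tau_a |h_a - h_{p(a)}|\).
Write \(h_v\) and \(h_{p(v)}\) as sums of increments \(h_a - h_{p(a)}\) along their paths in the anchor tree.
The stage \(i\) increments cancel unless \(\lambda_i\) divides the depth of \(v\).
So the increment at \(a = (i, w)\) is used only by \(v = w\) and by the cells \(v\) that are \(\lambda_i\) levels below \(w\).
These cells have total weight at most \(2\tau_a\), which proves the claim.
It now suffices to show that \(\opt = O(r \TV + \sum_v \loss_v(h_v))\).

For each cell \(v\), with the sums below ranging over its children, define
\[z_v := \tau_v h_v - \sum_u \tau_u h_u = \|\beta_v\| h_v - \sum_u \tau_u (h_u - h_v).\]
Since \(|h_v| \leq \sum_{w \supseteq v} |h_w - h_{p(w)}|\), we have \(\sum_v \|\beta_v\| |h_v| \leq \TV\).
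Hence \(\sum_v |z_v| \leq 2\TV\).
Let \(g^v := \sum_{w \subseteq v} z_w \mathbf{u}_w\).
By telescoping, the values of \(g^v\) sum to \(\tau_v h_v\).
We apply Lemma~\ref{lem:residual} to \(g := g^{\mathrm{root}}\), which has cost at most \(2\TV\).

For each \(j\), the flow \(g\) is the sum of the flows \(g^v\) over the cells of level \(j + r\), plus the terms \(z_w \mathbf{u}_w\) of higher level.
By Lemma~\ref{lem:hats}(c), one such term contributes \(O(|z_w|)\) to \(\sum_j \|P_j b - T_j g\|\) over all \(j\) for which its level exceeds \(j + r\).
Therefore
\[\opt = O\Big(\TV + \sum_{j=0}^{J} \ \sum_{v \text{ of level } j + r} \|\beta_v - T_j g^v\|\Big).\]

It remains to compare \(g^v\) with the guess that defines \(\loss_v(h_v)\).
Their difference is
\[g^v - \sum_{u \in \sub(v)} \tau_u h_v \mathbf{u}_u
= \sum_{w} z_w \mathbf{u}_w + \sum_{u \in \sub(v)} (g^u - \tau_u h_u \mathbf{u}_u) + \sum_{u \in \sub(v)} \tau_u (h_u - h_v) \mathbf{u}_u,\]
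where \(w\) ranges over the cells inside \(v\) whose level is above that of \(\sub(v)\).
We apply \(T_j\) to each of the three sums and add the norms over all \(v\).
\begin{itemize}
\item In the first sum, each \(w\) appears for at most \(2r\) cells \(v\).
By Lemma~\ref{lem:hats}(a), the total is \(O(r \TV)\).
\item In the second sum, each term is supported in \(u\), has values summing to zero, and has norm at most \(2\sum_{w \subseteq u} |z_w|\).
By Lemma~\ref{lem:hats}(b), the total is \(O(L 2^{-r} \TV) = O(\TV)\).
\item The third sum has norm at most \(\sum_w \tau_w |h_w - h_{p(w)}|\), taken over the cells \(w \subsetneq v\) at most \(2r\) levels below \(v\).
By Lemma~\ref{lem:hats}(a), the total is \(O(r\TV)\). \qedhere
\end{itemize}
\end{proof}

\subsection{Approximation ratio}

For each cell \(v\), define
\[F_v := \sum_{y \in v} f^*(y), \qquad \nu_v := \sum_{y \in v} |f^*(y)|, \qquad \omega_v := \tau_v + \nu_v, \qquad X_v := \frac{(F_v, \nu_v)}{\omega_v} \in \R^{d+1},\]
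with \(X_v := 0\) if \(\omega_v = 0\).
For depths \(t \leq t'\), let
\[\dev(t, t') := \sum_{v \text{ of depth } t} \ \sum_{u \subseteq v \text{ of depth } t'} \omega_u |X_u - X_v|.\]
A single deviation can be as large as \(\Omega(\opt)\).
The next lemma, which is the source of the square root, says that most are much smaller.

\begin{lemma}
\label{lem:martingale}
For any depths \(t_1 \leq t_1' \leq t_2 \leq t_2' \leq \dots \leq t_n \leq t_n'\), we have
\[\sum_{i=1}^n \dev(t_i, t_i') = O\big(\sqrt{n \log L} \cdot \opt\big).\]
\end{lemma}
\begin{proof}
Choose a random object, which is either a cell \(w\), with probability \(\|\beta_w\| / \omega_{\mathrm{root}}\), or a point \(y\), with probability \(|f^*(y)| / \omega_{\mathrm{root}}\).
Let \(Z := 0\) in the first case and \(Z := (f^*(y) / |f^*(y)|,\, 1)\) in the second.
At time \(t\) we reveal the depth \(t\) cell containing the object, or the object itself if it is a cell of smaller depth.
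This defines a filtration.
Let \(Z_t\) be the conditional expectation of \(Z\) at time \(t\).
When the object lies in the depth \(t\) cell \(v\), we have \(Z_t = X_v\).
Thus \(\dev(t,t') \leq \omega_{\mathrm{root}}\, \E|Z_{t'} - Z_t|\).

Let \(Y\) be one coordinate of \(Z\), and let \(Y_t\) be the same coordinate of \(Z_t\).
Let \(\pi := \opt / \omega_{\mathrm{root}}\).
Then \(|Y| \leq 1\) and \(\E|Y_t| \leq \E|Y| \leq \pi\), and \(\pi = \Omega(1/L)\) by~\eqref{eq:log}.
Consider the convex function
\[\Psi(s) := (\pi + |s|) \ln(1 + |s| / \pi) - |s|.\]
It satisfies \(\Psi''(s) = 1 / (\pi + |s|)\) and \(0 \leq \Psi(s) \leq |s| \ln(1 + |s|/\pi)\).
By Taylor's theorem and the martingale property, for \(t \leq t'\),
\[\E \Psi(Y_{t'}) - \E \Psi(Y_t) \geq \E \frac{(Y_{t'} - Y_t)^2}{2(\pi + |Y_t| + |Y_{t'}|)}.\]
The quantity \(\E\Psi(Y_t)\) is nonnegative, nondecreasing in \(t\), and at most \(\E\Psi(Y) \leq \pi \ln(1 + 1/\pi)\).
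So the left sides for our \(n\) pairs sum to at most \(\pi \ln(1 + 1/\pi)\).
By the Cauchy--Schwarz inequality,
\[\sum_{i=1}^n \E |Y_{t_i'} - Y_{t_i}| \leq \sqrt{\pi \ln(1 + 1/\pi)} \cdot \sqrt{6 \pi n} = O(\pi \sqrt{n \log L}).\]
Sum over the \(d + 1\) coordinates and multiply by \(\omega_{\mathrm{root}}\).
\end{proof}

The random shift is needed only to control the flow near cell boundaries.

\begin{lemma}
\label{lem:boundary}
The expectation over the shift of \(\sum_{j=0}^{J} \sum_{v \text{ of level } j + r} \|\beta_v - T_j (f^*|_v)\|\) is \(O(\opt)\).
\end{lemma}
\begin{proof}
Recall that \(P_j b = T_j f^*\).
By~\eqref{eq:parts}, entry \(x\) of \(\beta_v - T_j(f^*|_v)\) is zero if the box of \(x\) is contained in \(v\) or is disjoint from \(v\).
Otherwise, its absolute value is at most the sum of \(|f^*(y)|\) over the box.
In that case every point of the box has a coordinate within \(2^{j+1}\) of a multiple of \(2^{j + r}\).
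A given point of the support of \(f^*\) has such a coordinate with probability \(O(2^{-r})\).
Each point lies in \(2^d\) boxes, and each box meets at most \(2^d\) cells of level \(j + r\).
The expected total is therefore \(O(L 2^{-r} \opt) = O(\opt)\).
\end{proof}

\begin{lemma}
\label{lem:upper}
The expectation of \(\val\) over the shift is \(O(\sqrt{L} \log^2 L \cdot \opt)\).
\end{lemma}
\begin{proof}
Call a cell \(v\) \emph{heavy} if \(\nu_v \geq \tau_v\).
A cell is \emph{dead} if it lies inside a heavy cell (possibly itself), and \emph{live} otherwise.
The maximal heavy cells \(Q\) are disjoint, so
\begin{equation}
\label{eq:dead}
\sum_Q \tau_Q \leq \sum_Q \nu_Q \leq \opt.
\end{equation}
Let \(h_v := F_v / \tau_v\) for live cells and \(h_v := 0\) for dead cells.
Then \(|h_v| \leq 1\) always.
Give each anchor \((i,v)\) the label \(h_v\).
These labels need not lie in \(H\).
However, rounding each coordinate toward zero to a multiple of \(L^{-3}\) puts them in \(H\), and by~\eqref{eq:log} and~\eqref{eq:total} it changes the cost by \(O(r L \tau_{\mathrm{root}} / L^3) = O(\opt)\).
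So it suffices to bound the cost of the unrounded labels.

Write \(X_v = (X_v', X_v'')\) with \(X_v'' \in \R\), so that \(F_v = \omega_v X_v'\) and \(\tau_v = \omega_v (1 - X_v'')\).
If \(v\) is live, then \(X_v' = h_v (1 - X_v'')\).
Hence, for every \(u \subseteq v\),
\begin{equation}
\label{eq:key}
|F_u - \tau_u h_v| = \omega_u \big| (X_u' - X_v') + h_v (X_u'' - X_v'') \big| \leq \omega_u |X_u - X_v|.
\end{equation}

\emph{Changes of label.}
The root anchor has \(\tau_{\mathrm{root}} |h_{\mathrm{root}}| \leq \opt\).
Fix a stage \(i \geq 1\), and consider \(\tau_u |h_u - h_v|\) for an anchor \((i,u)\) with parent \((i-1,v)\).
If \(v\) is dead, then so is \(u\), and the term is zero.

If \(u\) is live, then so is \(v\), and the term equals the left side of~\eqref{eq:key}.
The depth of \(v\) is a multiple \(t\) of \(\lambda_{i-1}\).
The depth of \(u\) is \(t + o\) for one of \(\lambda_{i-1} / \lambda_i\) offsets \(o < \lambda_{i-1}\).
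For a fixed offset, the pairs \((t, t + o)\) do not overlap, and there are at most \(\lambda_0 / \lambda_{i-1}\) of them.
By Lemma~\ref{lem:martingale} and~\eqref{eq:windows}, these terms sum to
\[O\bigg( \frac{\lambda_{i-1}}{\lambda_i} \sqrt{\frac{\lambda_0}{\lambda_{i-1}} \log L} \cdot \opt \bigg) = O\big(\sqrt{L \log L} \cdot \opt\big).\]

If \(v\) is live and \(u\) is dead, the term is at most \(\tau_u\), and \(u \subseteq Q \subsetneq v\) for a maximal heavy cell \(Q\).
The cell \(Q\) determines \(v\), so only \(\lambda_{i-1} / \lambda_i = O(\sqrt{L})\) depths are possible for \(u\).
The cells of each such depth inside \(Q\) have total weight at most \(\tau_Q\).
By~\eqref{eq:dead}, these terms sum to \(O(\sqrt{L} \cdot \opt)\).

Including the factor \(r\) and all \(k\) stages, changes of label cost \(O(r k \sqrt{L \log L} \cdot \opt)\).

\emph{Losses.}
Dead cells have total loss at most \(\sum_Q \tau_Q \leq \opt\).
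For a live cell \(v\) of level \(j + r\),
\[\loss_v(h_v) \leq \|\beta_v - T_j(f^*|_v)\| + \sum_{u \in \sub(v)} \|T_j(f^*|_u - F_u \mathbf{u}_u)\| + 2^d \sum_{u \in \sub(v)} |F_u - \tau_u h_v|.\]
The first terms have expected sum \(O(\opt)\) by Lemma~\ref{lem:boundary}.
The second term is \(O(2^{-r} \nu_v)\) by Lemma~\ref{lem:hats}(b), and these sum to \(O(\opt)\).
By~\eqref{eq:key}, the third terms sum to at most \(2^d \sum_t \dev(t, \min\{t + 2r, L\})\).
Group the depths \(t\) by their residue modulo \(2r\).
Each group consists of \(O(L/r)\) pairs that do not overlap, so Lemma~\ref{lem:martingale} bounds the sum by \(O(\sqrt{L r \log L} \cdot \opt)\).

The terms \(\tau_a / L^2\) add \(O(\opt)\).
Since \(r = O(\log L)\) and \(k = O(\log\log L)\), the lemma follows.
\end{proof}

\section{Sketching the approximator}
\label{sec:sketch}

Fix the shift.
For an anchor \(a\) and \(h \in H\), let \(W_a(h)\) be the least cost contributed by the subtree of \(a\) when the parent of \(a\) has label \(h\).
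Then \(\val = W_{\mathrm{root}}(0)\).
Labeling the whole subtree with \(0\) and using~\eqref{eq:total} shows that \(W_a(h) \leq (r + 2)\tau_a \leq L \tau_a\).
We may therefore include a cap in the recurrence without changing its values:
\begin{equation}
\label{eq:dp}
W_a(h) = \min\Big\{ L\tau_a,\ \min_{h' \in H} \Big( r \tau_a |h - h'| + \frac{\tau_a}{L^2} + S_a(h') \Big) \Big\}.
\end{equation}
Here \(S_a(h') = \loss_v(h')\) if \(a = (k,v)\) is a leaf.
Otherwise \(S_a(h') = \sum_c W_c(h')\), summed over the children of \(a\).

We modify this recurrence in two steps.
First we replace each sum by a sampling estimate, obtaining values \(\tilde W\).
Then we replace the weights and coefficients by their sketched estimates, obtaining values \(\hat W\).
The algorithm computes only \(\hat W\).

\subsection{\(\tilde W\): Sampling the sums}

Let \(\eta := 1/(2k)\) and \(q := 64 / \eta^2\).
Let \(R = O(\log L)\) be an odd integer with \(|H| e^{-R/8} \leq L^{-5}\).
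For each stage \(i \geq 1\), let \(K_i\) be the smallest power of two that is at least \(4 \eta^{-1} \lambda_{i-1} 2^{d\lambda_{i-1}}\).

Each stage \(i\) anchor \(c\) receives numbers \(U_{c,t,e}\) for \(1 \leq t \leq R\) and \(1 \leq e \leq 2q\), each uniform in \(\{1/K_i, 2/K_i, \dots, 1\}\).
For fixed \(i\) and \(t\), they are pairwise independent and come from one hash function with an \(O(L)\)-bit seed.
The hash functions for different pairs \((i,t)\) are independent.

Given numbers \((m_c)\) indexed by the children of an anchor, define
\[\est(m) := \frac12 \operatorname*{median}_{1 \leq t \leq R} \Big( \text{the \(q\)th largest of the values } m_c / U_{c,t,e} \text{ over all } c, e \Big).\]

\begin{lemma}
\label{lem:est}
For fixed nonnegative \((m_c)\), we have \(\est(m) \in (1 \pm \eta) \sum_c m_c\) with probability at least \(1 - e^{-R/8}\).
\end{lemma}
\begin{proof}
Let \(m_* := \sum_c m_c\), which we may assume is positive, and fix \(t\).
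For \(\theta \geq m_*\), let \(N_\theta\) count the pairs \((c,e)\) with \(m_c / U_{c,t,e} \geq \theta\).
A pair is counted with probability \(\lfloor K_i m_c / \theta \rfloor / K_i\), and there are at most \(\eta K_i / 4\) children.
So
\[2q m_* / \theta - q\eta/2 \leq \E N_\theta \leq 2q m_* / \theta.\]
By pairwise independence, the variance of \(N_\theta\) is at most \(\E N_\theta \leq 2q\).
For \(\theta = 2(1 + \eta) m_*\) the mean is at most \(q - q\eta/2\), and for \(\theta = 2(1 - \eta) m_*\) it is at least \(q + q\eta/2\).
By Chebyshev's inequality, each of these two counts falls on the wrong side of \(q\) with probability at most \(8 / (q\eta^2) = 1/8\).
Thus the \(q\)th largest value lies in \(2(1 \pm \eta) m_*\) with probability at least \(3/4\).
Hoeffding's inequality gives the bound for the median.
\end{proof}

Define \(\tilde W\) by recurrence~\eqref{eq:dp}, with each sum over children replaced by \(\est((\tilde W_c(h'))_c)\).
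With only \(O(\log L)\) repetitions, the estimates at many anchors will be wrong.
The cap limits the damage.

\begin{lemma}
\label{lem:sampled}
With probability at least \(0.99\),
\[\val / 2 - \opt / L \ \leq\ \tilde W_{\mathrm{root}}(0) \ \leq\ 2(\val + \opt / L).\]
\end{lemma}
\begin{proof}
Call an internal anchor \emph{bad} if, for some \(h' \in H\), its estimate is not in \((1 \pm \eta) \sum_c \tilde W_c(h')\).
The values \(\tilde W_c\) depend only on hash functions of stages later than that of \(c\).
So by Lemma~\ref{lem:est}, each anchor is bad with probability at most \(L^{-5}\).

Let \(D_a\) be the sum of \(L \tau_c\) over all bad anchors \(c \preceq a\).
We claim that for each stage \(i\) anchor \(a\) and each \(h \in H\),
\[(1 - \eta)^{k - i} W_a(h) - D_a \ \leq\ \tilde W_a(h) \ \leq\ (1 + \eta)^{k - i} (W_a(h) + D_a).\]
At a leaf, \(\tilde W_a = W_a\).
If \(a\) is bad, then both values lie in \([0, L\tau_a]\), and \(D_a \geq L\tau_a\).
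Otherwise \(D_a = \sum_c D_c\), and the claim follows by summing the bounds for the children and substituting into~\eqref{eq:dp}.

We have \((1 - \eta)^k \geq 1/2\) and \((1 + \eta)^k \leq 2\).
By~\eqref{eq:log} and~\eqref{eq:total}, \(\E D_{\mathrm{root}} \leq L^{-4} \cdot 4L\tau_{\mathrm{root}} = O(\opt / L^2)\).
Markov's inequality finishes the proof.
\end{proof}

\subsection{\(\hat W\): Estimating the data}

The estimator magnifies an error in the value of a child \(c\) by at most
\[\xi_c := \max_{t,e} \lceil 1 / U_{c,t,e} \rceil.\]
We therefore define the \emph{scale} of an anchor by \(s_{\mathrm{root}} := 1\) and \(s_c := \xi_c\, s_{p(c)}\), and we will recover the data of each anchor with error inversely proportional to its scale.
The next lemma is the reason the sketch has polylogarithmic size.

\begin{lemma}
\label{lem:scale}
Every anchor \(a\) has \(\E s_a = O(L^3)\).
\end{lemma}
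\begin{proof}
For a stage \(i\) anchor \(c\), bounding the maximum by the sum gives
\[\E \xi_c \leq 2qR\,(2 + \ln K_i) = O(k^3 \lambda_{i-1} \log L).\]
The stages are independent.
By~\eqref{eq:windows},
\[\E s_a \leq \big(O(k^3 \log L)\big)^k \prod_{i} \lambda_i \leq (\log L)^{O(\log\log L)} \cdot 4L^2 = L^{2 + o(1)}. \qedhere\]
\end{proof}

Our sketch is that of Lemma~\ref{lem:family}, with \(\gamma := 2^{-d-3} L^{-3}\) and a parameter \(B\) chosen below.
We apply it to the following vectors, all of which are linear functions of \(b\):
\begin{itemize}
\item for each anchor \(a = (i,v)\), the concatenation of \(s_a \beta_w\) over all \(w \subseteq v\);
\item for each leaf \(a = (k,v)\) with \(v\) of level at least \(r\), and each \(u \in \sub(v)\), the concatenation of \(s_a \beta_w\) over all \(w \subseteq u\).
\end{itemize}
Their entries are multiples of \(2^{-dL}\), so we can treat them as integer vectors.
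Their total norm \(S\) is at most \(2\sum_a s_a \tau_a\).
By~\eqref{eq:log}, \eqref{eq:total}, and Lemma~\ref{lem:scale}, \(\E S = O(L^5 \opt)\).

Let \(\rho := S / B\).
When the sketch succeeds, dividing its answers by \(s_a\) gives the following data for each anchor \(a\).
We obtain \(\tau_a\) with error at most \(\gamma \tau_a + \rho / s_a\).
If \(a = (k,v)\) is a leaf, we also obtain each \(\tau_u\) for \(u \in \sub(v)\) with error at most \(\gamma \tau_u + \rho / s_a\), and each of the \(2^{rd}\) entries of \(\beta_v\) indexed by points of \(v\) with error at most \(\rho / s_a\).
Define \(\hat W\) exactly as \(\tilde W\), with the same numbers \(U_{c,t,e}\), but using these estimates at each anchor.

\begin{lemma}
\label{lem:sketched}
For a suitable \(B = L^{O(1)}\), with probability at least \(0.98\),
\[\tfrac12 \tilde W_{\mathrm{root}}(0) - \opt / L \ \leq\ \hat W_{\mathrm{root}}(0) \ \leq\ \tfrac32 \tilde W_{\mathrm{root}}(0) + \opt / L.\]
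\end{lemma}
\begin{proof}
Suppose the sketch succeeds.
The \emph{local part} of~\eqref{eq:dp} at \(a\) is \(r\tau_a|h - h'| + \tau_a / L^2\), plus \(\loss_v(h')\) if \(a\) is a leaf.
We have \(|h - h'| \leq 2\) and \(|\sub(v)| \leq 2^{2rd} = L^{O(1)}\).
So by Lemma~\ref{lem:hats}(a), using the estimates changes the local part by at most
\[(2r + 1 + 2^d)\, \gamma \tau_a + \rho_1 / s_a \ \leq\ \tau_a / (2L^2) + \rho_1 / s_a,\]
where \(\rho_1 = L^{O(1)} \rho\).
The local part is at least \(\tau_a / L^2\).
Its estimate therefore lies within a factor \(1 \pm 1/2\) of it, up to an additive \(\rho_1 / s_a\).
The same holds for the cap \(L\tau_a\) if we take \(\rho_1 \geq L\rho\).

The function \(\est\) is monotone and positively homogeneous.
Changing each argument \(m_c\) by at most \(\delta / \xi_c\) changes \(\est(m)\) by at most \(\delta\).
Since \(s_c = \xi_c s_a\) for each child \(c\) of \(a\), induction from the leaves gives, for every stage \(i\) anchor \(a\) and every \(h \in H\),
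\[\tfrac12 \tilde W_a(h) - (k - i + 1) \frac{\rho_1}{s_a} \ \leq\ \hat W_a(h) \ \leq\ \tfrac32 \tilde W_a(h) + (k - i + 1) \frac{\rho_1}{s_a}.\]
This induction holds for every outcome of the numbers \(U_{c,t,e}\), so it does not matter that the sketching errors depend on them.

By Markov's inequality, \(S = O(L^5 \opt)\) with probability at least \(0.99\).
In that case a suitable \(B = L^{O(1)}\) gives \((k+1)\rho_1 \leq \opt / L\).
\end{proof}

\section{Streaming algorithm}
\label{sec:main}

We can now state the main result.
As usual, the stream is fixed independently of the algorithm's random choices.

\begin{theorem}
\label{thm:main}
Fix \(d\).
Suppose proper demands \(b \in \Z^{[\Delta]^d}\) are given as a stream of additive integer updates of total absolute value at most \(M\).
There is a one-pass algorithm that maintains a linear sketch of \(b\) and, with probability at least \(2/3\), returns a number \(Z\) satisfying
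\[\opt(b) \ \leq\ Z \ \leq\ O\big(\sqrt{\log\Delta}\,(\log\log\Delta)^2\big) \cdot \opt(b).\]
Its space in bits, its time per update, and its time to compute \(Z\) are all \(\log^{O(1)} (\Delta M)\).
\end{theorem}
\begin{proof}
We choose the shift and the hash functions, maintain the sketch of Section~\ref{sec:sketch}, and compute \(\hat W_{\mathrm{root}}(0)\).
By Lemma~\ref{lem:lower}, \(\opt \leq C \cdot \val\) for a constant \(C\).
So for \(L\) larger than a constant, Lemmas~\ref{lem:sampled} and~\ref{lem:sketched} give
\[\val / 8 \leq \hat W_{\mathrm{root}}(0) \leq 4\,\val\]
with probability at least \(0.97\).
By Lemma~\ref{lem:upper} and Markov's inequality, \(\val = O(\sqrt{L} \log^2 L \cdot \opt)\) with probability at least \(0.9\).
We return \(Z := 8C \cdot \hat W_{\mathrm{root}}(0)\).
As \(L = O(\log\Delta)\), this has the stated accuracy.

Every scale is at most \(\prod_i K_i = 2^{O(L)}\), so Lemma~\ref{lem:family} applies with \(N = 2^{O(L)} M\).
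Since \(B\) and \(1/\gamma\) are \(L^{O(1)}\), the space bound follows.

An update to \(b\) changes at most \(2^d\) coefficients at each level.
Each coefficient belongs to \(O(L)\) of the sketched vectors, and the scale of each of those vectors can be computed from the hash functions.
This gives the update time.

Finally, the cap makes \(\hat W_a\) identically zero whenever the estimate of \(\tau_a\) is zero.
We therefore evaluate the recurrence only at the polylogarithmically many anchors listed by Lemma~\ref{lem:family}(b), and we use the value zero for all other children.
Each evaluation takes polylogarithmic time.
In particular, a loss involves \(L^{O(1)}\) subcells and entries, and the average of the multilinear function \(D\psi_{j,x}\) over a subcell is its value at the center of that subcell.
\end{proof}

Taking the median of \(O(\log(1/\delta))\) independent copies reduces the failure probability to \(\delta\).
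A standard rounding argument also removes almost all dependence of the ratio on the size of the grid.

\begin{corollary}
\label{cor:points}
Suppose in addition that the final demands are the difference of two multisets of at most \(n\) points each, where \(n\) is known in advance.
Then the ratio in Theorem~\ref{thm:main} can be replaced by \(O(\sqrt{\log D}\,(\log\log D)^2)\), where \(D = n \log\Delta\).
The space and time bounds become \(\log^{O(1)}(\Delta M n)\).
\end{corollary}
\begin{proof}
One copy of Theorem~\ref{thm:main} gives \(Z_0\) with \(\opt \leq Z_0 \leq \alpha\, \opt\), where \(\alpha = O(\log\Delta)\).
Note that \(1 \leq \opt \leq dn\Delta\).
In parallel, for each power of two \(E\) between \(1\) and \(2\alpha dn\Delta\), we independently sketch a compressed instance \(b^E\), defined as follows.

Let \(\Gamma := 128E\).
Let \(\sigma\) be the largest power of two that is at most \(E / (16\alpha dn)\), or \(1\) if that quantity is less than \(1\).
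Partition \(\Z^d\) into cubes of side \(\Gamma\) by a randomly shifted grid.
Replace each point by its offset within its cube, divided by \(\sigma\) and rounded down.
Then translate it along the first axis by \((d+1)\Gamma/\sigma\) times a pairwise independent hash of its cube into \([400n^2]\).
The map \(b \mapsto b^E\) is linear, and \(b^E\) is proper and lies in a grid of side \(O(\alpha n^3)\).

Consider the \(E\) with \(Z_0 \leq E < 2Z_0\).
With probability at least \(0.98\), no pair of an optimal matching is separated by the grid, and no two occupied cubes have the same hash value.
Then each cube has total demand zero, and \(\opt\) is the sum of the optima of the cubes.
The images of the cubes are farther apart than their diameters, so \(\opt(b^E)\) is likewise the sum of the optima of the images.
Rounding moves the points a total distance of at most \(2nd(\sigma - 1) \leq E / (8\alpha) \leq \opt / 4\).
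Hence \(\sigma \cdot \opt(b^E)\) is within a factor \(1 \pm 1/4\) of \(\opt\).
We return \(4\sigma/3\) times the estimate for \(b^E\), using medians so that each of the two estimates we rely on fails with probability at most \(0.1\).
\end{proof}

\end{document}
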